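\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\SD}{\mathcal D}
\newcommand{\SE}{\mathcal E}
\newcommand{\SG}{\mathcal G}
\newcommand{\SP}{\mathcal P}
\newcommand{\SU}{\mathcal U}
\newcommand{\N}{\mathbb N}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\by}{\mathbf y}
\newcommand{\rb}{\mathsf b}
\newcommand{\rt}{\mathsf t}
\newcommand{\M}{\mathsf M}
\newcommand{\code}{\operatorname{code}}

\begin{document}

\title[Lipschitz equivalence of carpets is undecidable]{Lipschitz equivalence of Bedford--McMullen carpets is undecidable}
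\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two totally disconnected Bedford--McMullen carpets are bi-Lipschitz equivalent. From any two-counter machine we construct two carpets, whose digit sets differ by moving one digit by one column, and which are equivalent exactly when the machine halts. Thus the classification problem for these carpets has no effective solution, and no computable list of invariants is complete.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Two metric spaces $X$ and $Y$ are \emph{Lipschitz equivalent}, written $X\sim Y$, if there are a bijection $f:X\to Y$ and a constant $L\ge1$ such that $f$ and $f^{-1}$ are $L$-Lipschitz. The classification of Cantor sets under this relation goes back to Cooper and Pignataro \cite{CP} and to Falconer and Marsh \cite{FM}. This paper concerns the simplest self-affine sets.

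Take integers $2\le m<n$ and a \emph{digit set} $\SD\subset\{0,\dots,n-1\}\times\{0,\dots,m-1\}$. The \emph{Bedford--McMullen carpet} $E=K(n,m,\SD)$ is the attractor of the maps
$$S_d(z)=\operatorname{diag}(n^{-1},m^{-1})(z+d),\qquad d\in\SD,$$
see \cite{Bed,Mc}. The numbers $a_j=\#\{i:(i,j)\in\SD\}$ form its \emph{distribution sequence}, and row $j$ is \emph{vacant} if $a_j=0$. The self-affine measure $\mu_E$ with equal weights is the \emph{uniform Bernoulli measure} of $E$. We write $\mathcal M_t$ for the class of totally disconnected carpets, and $\mathcal M_t(n,m)$ for those on a given grid.

For the self-similar analogue $n=m$, Xi and Xiong \cite{XX}, following Rao, Ruan and Xi \cite{RRX}, showed that the totally disconnected sets on a given grid are classified by $\#\SD$. For $n>m$, Li, Li and Miao \cite{LLM} proved that the distribution sequence determines the Lipschitz class in $\mathcal M_t(n,m)$ under a vertical separation condition. In the other direction there is a growing list of invariants. Miao, Xi and Xiong \cite{MXX} showed that the presence of a vacant row is one. Rao, Yang and Zhang \cite{RYZ} proved that bi-Lipschitz maps in $\mathcal M_t(n,m)$ preserve $\mu_E$ up to a bounded factor, so that its multifractal spectrum and its doubling property are invariants. Yang and Zhang \cite{YZ} then classified the carpets in $\mathcal M_t(n,m)$ that have uniform fibers and a vacant row. Banaji and Kolossv\'ary \cite{BK} obtained the invariance of the spectrum without total disconnectedness. Rao, Xu and Zhang \cite{RXZ} proved that, outside a small class, the distribution sequence is an invariant up to permutation.

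The goal of these works is a complete classification. Banaji and Kolossv\'ary \cite[Question 2.8]{BK} ask for an explicit necessary and sufficient condition which determines, from the two iterated function systems, whether two carpets are Lipschitz equivalent. We show that no such condition can be checked by an algorithm, even in $\mathcal M_t$.

\begin{theorem}\label{thm:main}
There is an algorithm which, given a two-counter machine $\M$, produces an integer $m$ and two digit sets $\SD,\SD'$ such that the carpets $E=K(m^2,m,\SD)$ and $F=K(m^2,m,\SD')$ have the following properties.

(i) They are totally disconnected and have vacant rows.

(ii) $\SD'$ is obtained from $\SD$ by moving one digit one column to the right.

(iii) $E\sim F$ if and only if $\M$ halts.

\noindent In particular, Lipschitz equivalence of totally disconnected Bedford--McMullen carpets is undecidable.
\end{theorem}

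By (ii), the two carpets have the same distribution sequence. The theorem also limits what can be gained from further invariants. Call a sequence $(I_k)_{k\ge1}$ of real-valued Lipschitz invariants on $\mathcal M_t$ \emph{computable} if an algorithm, given $k$ and $(n,m,\SD)$, evaluates $I_k(K(n,m,\SD))$ to any prescribed accuracy.

\begin{cor}\label{cor:main}
(i) For every computable sequence of Lipschitz invariants there are $E,F\in\mathcal M_t$ which are not equivalent, although $I_k(E)=I_k(F)$ for all $k$.

(ii) For equivalent carpets in $\mathcal M_t$, the least possible constant $L$ is not bounded by any computable function of the grids and digit sets.

(iii) One can write down $E,F\in\mathcal M_t$ such that, if ZFC is consistent, the statement $E\not\sim F$ is true but not provable in ZFC.
\end{cor}

The proof rests on a new invariant. In our carpets, the parts lying just above and just below certain horizontal lines meet in finitely many points. The number of these \emph{contact points}, written in a suitable base, is a concatenation of words attached to the rows. We show that a bi-Lipschitz map preserves these numbers on suitable cylinders (Theorem~\ref{thm:nec}), so it has to refactorize words with bounded look-ahead. Conversely, if such a refactorization exists, then a bi-Lipschitz map exists (Theorem~\ref{thm:suf}). The main difficulty in the converse is that a word may have different numbers of factorizations in the two carpets. Finally we encode a counter machine in the refactorization problem.

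\begin{remark}
Undecidable problems about general affine iterated function systems and graph-directed systems were found by Dube \cite{Dube} and by Jolivet and Kari \cite{JK}. They concern intersections, connectivity and interior points. Our encoding uses three devices from automata theory: detecting an incorrect run of a counter machine by weights \cite{ABK}, forcing an automaton to guess the last letter of its input \cite{CL,FJLW}, and storing a state in the length of a run of blanks \cite{KL}. The absorption of a surplus in a branching tree, used in Lemma~\ref{lem:compare}(ii), is familiar from the work of Whyte \cite{Wh}.
\end{remark}

\begin{remark}
The carpets in Theorem~\ref{thm:main} have touching cylinders, and their uniform Bernoulli measures are not doubling. Both facts are used. We make no claim about strongly separated carpets or about the doubling case.
\end{remark}

Section~\ref{sec:coded} introduces the carpets we work with. The necessary condition is proved in Section~\ref{sec:nec}, and the sufficient condition in Sections~\ref{sec:lift} and~\ref{sec:suf}. Section~\ref{sec:machine} translates a machine into words. Section~\ref{sec:proof} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

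\section{\textbf{Basic rectangles of coded carpets}}\label{sec:coded}

For a word or sequence $w$, we write $|w|$ for its length and $w|k$ for its prefix of length $k$. For a word $w$ of integers, $w(t)$ is its $t$-th symbol, and $w(t)=0$ if $t>|w|$. The set of finite words over $X$ is $X^*$, and products of sets of words mean concatenation. A \emph{basic rectangle} of rank $k$ is a set $S_{d_1}\circ\dots\circ S_{d_k}([0,1]^2)$. The set of non-vacant rows is denoted by $\SE$.

\begin{defi}\label{def:coded}
Let $B\ge3$, $\Lambda\ge3$ and $n=m^2$. The carpet $E=K(n,m,\SD)$ is \emph{coded} if each $j\in\SE$ carries a \emph{pattern} $w_j\in\{0,\dots,B-2\}^*$ of length $l_j\le\Lambda$, and $\SE$ is divided into \emph{frame}, \emph{wide}, \emph{start} and \emph{plain} rows, so that the following hold.
\begin{enumerate}
\item[(C1)] Row $j$ has $B^{l_j}$ digits. Index them from left to right by $\{0,\dots,B-1\}^{l_j}$ in lexicographic order. Two consecutive indices have the form
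\begin{equation}\label{eq:consec}
\eta\,i\,(B-1)^r,\qquad \eta\,(i+1)\,0^r,
\end{equation}
and these two digits lie in neighbouring columns if and only if $i<w_j(|\eta|+1)$.
\item[(C2)] There are four frame rows: $\rb=0$, $\rt=m-1$, $\lambda^-$ and $\lambda^+=\lambda^-+1$. The last two are the only neighbouring rows in $\SE$. The pattern of $\rb$ is $00$, and the other three have pattern $0$. The rows $\rb,\lambda^+$ use column $0$, and their rectangles lie in the left third of $[0,1]^2$. The rows $\rt,\lambda^-$ use column $n-1$, and their rectangles lie in the right third.
\item[(C3)] Wide rows use both columns $0$ and $n-1$. Start rows and plain rows use neither.
\item[(C4)] The wide rows come in pairs of \emph{twins} with equal patterns. One pair has pattern $0^\Lambda$.
\item[(C5)] The patterns of plain rows consist of zeros. For each $0\le l\le\Lambda$, at least two, and at least three quarters, of the rows with $l_j=l$ are plain. All rows with $l_j=0$ are plain.
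\end{enumerate}
Two coded carpets are \emph{companions} if they have the same $B,\Lambda,m$, the same rows of each kind, the same lengths $l_j$, and the same patterns except possibly in the start rows.
\end{defi}

A coded carpet has a vacant row and no full row, so it is totally disconnected \cite[Section 5]{RYZ}. We denote the set of wide rows by $\SG$.

A word $u=y_1\dots y_k\in\SE^*$ is called an \emph{address}, and $l(u)=\sum_i l_{y_i}$ is its \emph{weight}. The \emph{strip} $u$ is the set $[0,1]\times(\sum_i y_im^{-i}+[0,m^{-k}])$. It contains $B^{l(u)}$ basic rectangles of rank $k$. By concatenating the indices of their digits, we index them from left to right by $\{0,\dots,B-1\}^{l(u)}$ in lexicographic order. Two of them are \emph{adjacent} if they share a side.

A \emph{coding} is a pair $(y,x)$, where $y\in\SE^\N$ and $x$ is a string over $\{0,\dots,B-1\}$ of length $l(y)=\sum_i l_{y_i}\le\infty$. It determines the point $\pi_E(y,x)$ which lies, for every $k$, in the rectangle of the strip $y|k$ with index $x|l(y|k)$. The map $\pi_E$ is onto $E$.

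Define the \emph{record} $\bw(u)$, a word of length $l(u)$, as follows. The empty address has the empty record, and
$$
\bw(uj)=\begin{cases}\bw(u)\,w_j&\text{if }j\in\SG,\\ 0^{l(u)}\,w_j&\text{if }j\notin\SG.\end{cases}
$$
The \emph{contact number} of $u$ is
$$p(u)=\sum_{t\ge1}\bw(u)(t)\,B^{t-1}.$$
Thus two addresses have the same contact number if and only if their records agree up to final zeros. We write $\bw_E$ and $p_E$ when the carpet has to be specified.

\begin{example}
Let $j$ be a start row with pattern $10$ and let $g$ be a wide row with pattern $01$. Then $\bw(jg)=1001$ and $p(jg)=1+B^3$, whereas $\bw(gj)=0010$ and $p(gj)=B^2$.
\end{example}

The two \emph{ends} of an address $u$ are the sequences
$$u^-=u\lambda^-\rt^\infty,\qquad u^+=u\lambda^+\rb^\infty.$$
They are the two $m$-ary expansions of one height, which is a multiple of $m^{-|u|-1}$. The horizontal line at this height is the \emph{seam} of $u$. Different addresses have different seams. A \emph{contact point} of $u$ is a point which has a coding with $y=u^-$ and a coding with $y=u^+$.

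\begin{lemma}\label{lem:geo}
(i) Two different strips with addresses in $\SE^k$ are at distance at least $m^{-k}$, unless they are $u^-|k$ and $u^+|k$ for some $u$ with $|u|<k$.

(ii) The rectangles of the strip $u$ with the indices \eqref{eq:consec} are adjacent if and only if $i<\bw(u)(|\eta|+1)$.

(iii) Let $|u|<k$. A rectangle of the strip $u^-|k$ meets a rectangle of the strip $u^+|k$ if and only if their indices are prefixes of
$$x^-=\eta\,i\,(B-1)^\infty\quad\text{and}\quad x^+=\eta\,(i+1)\,0^\infty$$
respectively, for some $\eta$ and $i$ with $i<\bw(u)(|\eta|+1)$. For such $\eta$ and $i$ we have $\pi_E(u^-,x^-)=\pi_E(u^+,x^+)$. The address $u$ has exactly $p(u)$ contact points.
\end{lemma}

\begin{proof}
Item (i) holds because $\lambda^-,\lambda^+$ are the only neighbouring rows in $\SE$.

We prove (ii) by induction. Take two consecutive rectangles of the strip $uj$. If $|\eta|\ge l(u)$, they have the same parent and (C1) applies. Otherwise they are the last child and the first child of two consecutive parents. They are then adjacent exactly when the parents are adjacent and row $j$ uses both extreme columns, that is, $j\in\SG$.

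The rectangles of the strip $u\lambda^-$ lie in the right thirds of their parents, and those of $u\lambda^+$ lie in the left thirds. So a common point of two rectangles as in (iii) lies on the common side of two adjacent rectangles of the strip $u$. The lower rectangle must be the rightmost descendant of the left one, and the upper rectangle the leftmost descendant of the right one. By (C2), these descendants do reach the common side, for every $k$. Hence the contact points of $u$ correspond bijectively to the adjacent pairs in the strip $u$. By (ii) there are $\sum_t\bw(u)(t)B^{t-1}$ such pairs.
\end{proof}

\section{\textbf{Invariance of contact numbers}}\label{sec:nec}

In this section $E$ and $F$ are companions, and $f:E\to F$ is a bi-Lipschitz bijection with constant $L$. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{RYZ}}]\label{thm:RYZ}
If $E,F\in\mathcal M_t(n,m)$ and $f:E\to F$ is a bi-Lipschitz bijection, then there is $c_0>0$ such that $c_0^{-1}\mu_E(A)\le\mu_F(f(A))\le c_0\mu_E(A)$ for all Borel sets $A\subset E$.
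\end{theorem}

Rao, Xu and Zhang \cite{RXZ} proved that a bi-Lipschitz map between non-doubling carpets preserves the set of points with two vertical codings. We need a version which also controls the length of the address. The proof follows their idea of comparing the measures on the two sides of the point.

\begin{lemma}\label{lem:contact}
There is an integer $C_1$ such that $f$ and $f^{-1}$ send every contact point of an address $u$ to a contact point of an address $u'$ with $\big||u'|-|u|\big|\le C_1$.
\end{lemma}

\begin{proof}
All implicit constants depend only on $E$, $F$ and $f$. Let $k\ge1$, let $v\in\SE^{2k}$ and let $\xi$ be an index of length $l(v|k)$. The points with a coding that begins with $(v,\xi)$ form an \emph{approximate square} $Q$ of rank $k$ with address $v$. It lies in a grid square of side $n^{-k}$, and different approximate squares lie in different grid squares. With $N=\#\SD$, we have (see \cite{Mc} or \cite[Section 6]{RYZ})
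\begin{equation}\label{eq:mass}
\mu_E(Q)=B^{\,l(v)-l(v|k)}N^{-2k}.
\end{equation}
In particular, an approximate square and its parent have comparable measures. Moreover, $Q$ has a point at distance at least $n^{-k-1}$ from the boundary of its grid square. To find one, take the $(k+1)$-st digit outside the columns $0$ and $n-1$, and take $y_{2k+1}$ plain.

Let $z$ be a contact point of $u$ and let $k>|u|$. Then $z$ lies in approximate squares $Q^\pm$ of rank $k$ with addresses $u^\pm|2k$. By (C2) and \eqref{eq:mass}, $\mu_E(Q^+)=B^k\mu_E(Q^-)$.

The set $f(Q^+)$ meets $O(1)$ approximate squares of rank $k$. By Theorem~\ref{thm:RYZ}, one of them, $Q_1$, satisfies $\mu_F(Q_1)\gtrsim\mu_E(Q^+)$. The set $f(Q^-)$ contains a ball of $F$ of radius $n^{-k-1}/L$, and hence an approximate square of rank $k+O(1)$. The ancestor $Q_2$ of rank $k$ of this square satisfies $\mu_F(Q_2)\lesssim\mu_E(Q^-)$. Thus $Q_1$ and $Q_2$ lie within $O(n^{-k})$ of $f(z)$, and
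\begin{equation}\label{eq:ratio}
\mu_F(Q_1)/\mu_F(Q_2)\gtrsim B^k.
\end{equation}

Let $v_1,v_2$ be the addresses of $Q_1,Q_2$. For a suitable constant $c_1$ and $k\ge c_1$, the strips $v_1|(2k-c_1)$ and $v_2|(2k-c_1)$ are less than $m^{-(2k-c_1)}$ apart. If they were equal, the ratio in \eqref{eq:ratio} would be at most $B^{c_1\Lambda}$. So once $k$ exceeds a constant, Lemma~\ref{lem:geo}(i) shows that they are prefixes of the two ends of an address $u_k$. Corresponding letters of these ends agree up to position $|u_k|$, and afterwards their weights differ by at most $1$. The ratio is therefore at most $B^{2k-|u_k|+c_1\Lambda}$, which gives $|u_k|\le k+O(1)$.

The seams of $u_k$ and $u_{k+1}$ are within $O(m^{-2k})$ of $f(z)$, and their heights are multiples of $m^{-k-O(1)}$. Hence there is a constant $c_2$ such that $u_k$ equals a fixed address $u'$ for all $k\ge|u|+c_2$, and then $|u'|\le|u|+O(1)$. Letting $k\to\infty$, we see by compactness that $f(z)$ has codings along both ends of $u'$. The same argument for $f^{-1}$ gives $|u|\le|u'|+O(1)$.
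\end{proof}

\begin{theorem}\label{thm:nec}
Let $E$ and $F$ be companions with $E\sim F$. Then there is an integer $C\ge1$ with the following property. For every finite set $\SU$ of addresses with $p_E(u)\ge2$, there is a map $u\mapsto\hat u$ from $\SU$ to $\SE^*$ such that

(a) $p_F(\hat u)=p_E(u)$;

(b) $|u|\le|\hat u|\le|u|+C$;

(c) if $u_1,u_2\in\SU$ have the same first $i$ letters, and the $i$-th letter of $\hat u_1$ is not a frame row, then $\hat u_1$ and $\hat u_2$ have the same first $i$ letters.
\end{theorem}

\begin{proof}
Choose an integer $C_2\ge C_1$ with $m^{C_2}>2L$, and put $C=C_1+C_2$. Given $\SU$, let $H$ be the largest length in $\SU$. Take $k>H+C_2$ so large that, with $k_0=k-C_2$,
$$Ln^{1-k_0}<m^{-(k+H+2C_1+1)}.$$
Then
\begin{equation}\label{eq:sep}
\text{seams of different addresses of length $\le k+H+2C_1$ are more than $Ln^{1-k_0}$ apart.}
\end{equation}

Let $o$ be a row of weight $0$. The strip $o^k$ contains a single rectangle. For $u\in\SU$, let $Z(u)$ be the set of contact points of $o^ku$ in $E$. Since $\bw_E(o^ku)=\bw_E(u)$, this set has $p_E(u)$ elements. Its diameter is at most $n^{-k}$, so
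\begin{equation}\label{eq:diam}
\operatorname{diam}f(Z(u))<n^{-k_0}.
\end{equation}
By Lemma~\ref{lem:contact} and \eqref{eq:sep}, $f(Z(u))$ consists of contact points of a single address $u'$, and $|u'|$ differs from $k+|u|$ by at most $C_1$. Applying the same two facts to $f^{-1}$, we find that
\begin{equation}\label{eq:all}
\text{every contact point of $u'$ within $n^{1-k_0}$ of $f(Z(u))$ belongs to $f(Z(u))$.}
\end{equation}
Define $\hat u$ by $u'=(u'|k_0)\,\hat u$. Then (b) holds.

Since $f(Z(u))$ has at least two points, \eqref{eq:diam} shows that one of them, $z$, has first coordinate outside $n^{-k_0}\mathbb Z$. So $z$ lies in only one rectangle $P$ of the strip $u'|k_0$, and both of its codings pass through $P$. Suppose that the $k_0$-th letter of $u'$ is a row with more than one digit. Changing the $k_0$-th digit in both codings then gives a contact point of $u'$ whose distance from $z$ lies in $[n^{-k_0},n^{1-k_0}]$. This contradicts \eqref{eq:diam} and \eqref{eq:all}.

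Hence that letter has weight $0$ and is plain. So the rectangles of the strip $u'|k_0$ are at least $n^{-k_0}$ apart. By \eqref{eq:diam} and \eqref{eq:all}, $f(Z(u))$ is exactly the set of contact points of $u'$ in $P$. This set is the image of the set of contact points of $\hat u$ under the affine map of $[0,1]^2$ onto $P$. This proves (a).

Let $u_1,u_2$ and $i$ be as in (c). Then $Z(u_1)\cup Z(u_2)$ has diameter at most $n^{-k}+m^{-k-i}\le2m^{-k-i}$. So the seams of $u_1'$ and $u_2'$ are less than $m^{-(k_0+i)}$ apart, and the same holds for the strips $u_1'|(k_0+i)$ and $u_2'|(k_0+i)$. The first of these addresses does not end with a frame row, so they are equal by Lemma~\ref{lem:geo}(i).
\end{proof}

\section{\textbf{From symbolic maps to bi-Lipschitz maps}}\label{sec:lift}

Let $E$ and $F$ be companions. We call a bijection $\Phi:\SE^\N\to\SE^\N$ \emph{admissible} if there is an integer $C_0\ge1$ such that the following conditions hold for $\Phi$, and also for $\Phi^{-1}$ with $E$ and $F$ exchanged.
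\begin{enumerate}
\item[(A1)] If $y|(k+C_0)=\bar y|(k+C_0)$, then $\Phi(y)|k=\Phi(\bar y)|k$.
\item[(A2)] $l(\Phi(y)|k)\le l(y|(k+C_0))$ for all $y$ and $k$.
\item[(A3)] For every address $u$ there is an address $u'$ such that $\Phi(u^\pm)=(u')^\pm$, $|u'|\ge|u|-C_0$ and $p_F(u')=p_E(u)$.
\end{enumerate}

\begin{lemma}\label{lem:lift}
If there is an admissible map, then $E\sim F$.
\end{lemma}

\begin{proof}
Condition (A2) for $\Phi$ and $\Phi^{-1}$ gives $l(\Phi(y))=l(y)$. So $(y,x)\mapsto(\Phi(y),x)$ is a bijection between the sets of codings. We claim that, for $k\ge C_0$,
$$|\pi_E(y,x)-\pi_E(\bar y,\bar x)|<n^{-k}\quad\Longrightarrow\quad|\pi_F(\Phi(y),x)-\pi_F(\Phi(\bar y),\bar x)|\le6n^{C_0-k}.$$
Together with the same claim for $\Phi^{-1}$, this shows that $\pi_E(y,x)\mapsto\pi_F(\Phi(y),x)$ is a well-defined bi-Lipschitz bijection.

Assume the inequality on the left. By Lemma~\ref{lem:geo}(i), the addresses $y|2k$ and $\bar y|2k$ are equal or are prefixes of the two ends of one address. By (A1) and (A3), the same is true of $\Phi(y)|(2k-C_0)$ and $\Phi(\bar y)|(2k-C_0)$. So the vertical distance between the images is at most $2m^{C_0-2k}\le2n^{C_0-k}$.

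For the horizontal distance, note that the two rectangles of rank $k$ given by $(y,x)$ and $(\bar y,\bar x)$ intersect. We use only this fact.

\emph{Case 1: $y|k=\bar y|k=v$.} The indices $x|l(v)$ and $\bar x|l(v)$ belong to equal or adjacent rectangles of the strip $v$. Let $v'$ be given by (A3). By (A1), the address $\tilde v=v'|(k-C_0)$ is a prefix of both $\Phi(y)$ and $\Phi(\bar y)$. By (A2), $l(\tilde v)\le l(v)$. If $x|l(\tilde v)\ne\bar x|l(\tilde v)$, then these two indices have the form \eqref{eq:consec}, with $|\eta|<l(\tilde v)$ and
$$i<\bw_E(v)(|\eta|+1)=\bw_F(v')(|\eta|+1).$$
The prefix of $\bw_F(v')$ of length $l(\tilde v)$ is either $\bw_F(\tilde v)$ or a word of zeros. Here it contains a non-zero symbol, so it is $\bw_F(\tilde v)$. By Lemma~\ref{lem:geo}(ii), the images always lie in equal or adjacent rectangles of the strip $\tilde v$. Their horizontal distance is at most $2n^{C_0-k}$.

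\emph{Case 2: $y|k\ne\bar y|k$.} We may assume that $y|k=u^-|k$ and $\bar y|k=u^+|k$ with $|u|<k$. Let $x^\pm$ be as in Lemma~\ref{lem:geo}(iii). Case 1 applies to the codings $(y,x)$ and $(u^-,x^-)$, and to the codings $(\bar y,\bar x)$ and $(u^+,x^+)$. By (A3) and Lemma~\ref{lem:geo}(iii), $\pi_F(\Phi(u^-),x^-)=\pi_F(\Phi(u^+),x^+)$. So the horizontal distance is at most $4n^{C_0-k}$.
\end{proof}

\section{\textbf{A sufficient condition for Lipschitz equivalence}}\label{sec:suf}

For $g=g_1\dots g_k\in\SG^*$, put $w_g=w_{g_1}\cdots w_{g_k}$.

\begin{theorem}\label{thm:suf}
Let $E$ and $F$ be companions. Suppose that for some $T\ge1$ the set of words
\begin{equation}\label{eq:hyp}
\{w_jw_g:\ j\in\SE\setminus\SG,\ g\in\SG^T\}
\end{equation}
is the same for $E$ and for $F$. Then $E\sim F$.
\end{theorem}

Multiplicities are ignored in \eqref{eq:hyp}. We shall construct an admissible map by refining partitions alternately on the two sides. Let $s=\#\SE$. Fix integers $r$, $R$, $c$ and $C$, in this order, such that
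\begin{equation}\label{eq:const}
R=2^r\ge2s^{T+1},\quad c=T+r,\quad C\ge2c+c\Lambda,\quad R^24^{-C}\le\tfrac18,\quad 2s^{2c}2^{-C}\le\tfrac18.
\end{equation}

\subsection{Contexts}
In this section, primed addresses and sets refer to $F$, and their unprimed counterparts refer to $E$. The \emph{context} of an address $u$ is $\kappa(u)=(|u|,\bw(u))$, computed in the carpet to which $u$ refers. It determines $l(u)$, $p(u)$, and the context of $ug$ for each $g\in\SG^*$. For a context $\kappa=(k,w)$, put $\kappa^*=(k+c,w0^{c\Lambda})$. We say that $u$ and $u'$ are \emph{linked} if $\kappa(u')=\kappa(u)^*$ or $\kappa(u)=\kappa(u')^*$. Linked addresses have equal contact numbers, and their lengths differ by $c$.

Two subsets of $\SE^k$ are \emph{balanced} if they have equally many addresses of each weight. An address is \emph{ripe} if it ends with $T$ wide letters. We write $W\approx_\rho W'$ if, for every context, each of the sets $W,W'$ has at most $\rho$ times as many ripe addresses with this context as the other. This relation is preserved under disjoint unions, and under restriction to a set of lengths.

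\begin{lemma}\label{lem:compare}
(i) If $A,A'\subset\SE^k$ are balanced, then $A(\SE\setminus\SG)\SG^*\approx_{R/2}A'(\SE\setminus\SG)\SG^*$.

(ii) Let $W,W'$ be sets of addresses of length at least $k$ such that $W\approx_RW'$, $W\SG\subset W$ and $W'\SG\subset W'$. Let $V\subset W$ and $V'\subset W'$ be obtained by deleting some addresses of length less than $k+c$. Then there is a bijection $V\to V'$ which sends every address to a linked one.
\end{lemma}

\begin{proof}
(i) A ripe address in either set has the form $vjg\tilde g$, with $v$ in $A$ or $A'$, $j\notin\SG$, $g\in\SG^T$ and $\tilde g\in\SG^*$. Its context depends only on $l(v)$, $\tilde g$ and the word $w_jw_g$. The number of pairs $(j,g)$ that produce a given word is at most $s^{T+1}\le R/2$. By hypothesis, it vanishes for both carpets or for neither.

(ii) By (C4), an address in $V$ with context $\kappa$ has at least $2^c$ ripe extensions in $W$ with context $\kappa^*$. Since $2^c\ge R$, the set $W'$ has at least as many addresses with context $\kappa^*$ as $V$ has with context $\kappa$. If $\kappa$ occurs in $V$, these addresses have length at least $k+c$, so they lie in $V'$. As $\kappa\mapsto\kappa^*$ is injective, we obtain an injection $V\to V'$ which changes each context $\kappa$ to $\kappa^*$. There is a similar injection $V'\to V$. Both increase length, so they split $V\sqcup V'$ into infinite chains, each with a first element. In each chain, pair the first element with the second, the third with the fourth, and so on.
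\end{proof}

\subsection{Stages}
For $A\subset\SE^k$, let $[A]=\{y\in\SE^\N:y|k\in A\}$. A \emph{stage of rank $k$} has two ingredients. The first is a one-to-one \emph{matching} between some addresses for $E$ and some addresses for $F$, all of length less than $k$, in which matched addresses are linked. The second is a pair of partitions of $\SE^k$ into non-empty parts, one for each carpet, with a bijection $A\mapsto A'$ between the parts. We require the following for every part $A$.
\begin{enumerate}
\item[(S1)] $A$ and $A'$ are balanced, and $A\SG^T\approx_RA'\SG^T$.
\item[(S2)] If $u$ is matched with $u'$, then for each sign, $u^\pm\in[A]$ if and only if $(u')^\pm\in[A']$. An unmatched address for $E$ has both ends or neither end in $[A]$, and likewise for $F$ and $[A']$.
\item[(S3)] There is a bijection from the unmatched addresses with ends in $[A]$ to the unmatched addresses with ends in $[A']$ which sends every address to a linked one.
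\end{enumerate}
The empty matching and the trivial partitions form a stage of rank $0$. Indeed, $\SE^*$ is the disjoint union of $\SG^*$ and the sets $\SE^i(\SE\setminus\SG)\SG^*$, $i\ge0$, and an address in $\SG^*$ has the same context in both carpets. So $\SE^*\approx_R\SE^*$ by Lemma~\ref{lem:compare}(i), and (S3) follows from Lemma~\ref{lem:compare}(ii).

\begin{lemma}\label{lem:refine}
Given a stage of rank $k$, there is a stage of rank $k+C$ with the following properties. Its matching extends the given one and includes all addresses of length less than $k+c$ on both sides. Its parts for $E$ are the sets $v\SE^C$, $v\in\SE^k$. If $v$ lies in the part $A$ of the given stage, then the partner of $v\SE^C$ is contained in $A'\SE^C$.

The same holds with $E$ and $F$ exchanged.
\end{lemma}

\begin{proof}
Put $h=k+C$. We treat each pair of parts $A,A'$ separately.

\medskip
\emph{Step 1: the matching.} Add to the matching those pairs of the bijection in (S3) in which at least one address has length less than $k+c$. Now all matched addresses have length less than $k+2c\le h$. Every unmatched address with an end in $[A]$ or $[A']$ has length at least $k+c$, and so it extends an element of $A$ or $A'$ respectively.

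\medskip
\emph{Step 2: owners.} Label the two twins of each pair by $0$ and $1$. For $\alpha'\in A'\SG^T$ and $\varepsilon\in\{0,1\}^r$, define the \emph{share} $(\alpha',\varepsilon)$ to be the set of all $\alpha'g$ such that $g\in\SG^r\SG^*$ and the first $r$ letters of $g$ have the labels $\varepsilon$. There are $R$ shares for each $\alpha'$. By (S1), we can allot all shares to the elements of $A\SG^T$ so that each $\alpha\in A\SG^T$ receives at least one and at most $R^2$ shares, all with $\kappa(\alpha')=\kappa(\alpha)$. Choose also a weight-preserving bijection $\beta:A\to A'$.

Let $u'$ be an address of length at least $k+c$ which extends an element of $A'$. Call it \emph{old} if all its letters after the $k$-th are wide, and \emph{new} otherwise. We give $u'$ an \emph{owner} in $A$. An old address lies in exactly one share; if this share is allotted to $\alpha$, the owner is $\alpha|k$. The owner of a new address $u'$ is $\beta^{-1}(u'|k)$. Appending a wide letter does not change the owner.

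\medskip
\emph{Step 3: the partition.} We distribute the addresses $\omega\in A'\SE^C$ among sets $A'_v$, $v\in A$. The set $A'_v$ will be the partner of $v\SE^C$. An address $\omega$ can be written in at most one way as $(u')^\pm|h$ with $|u'|<h$, and in that case it ends with a frame letter. We first apply three rules.
\begin{enumerate}
\item[(R1)] If $\omega=(u')^\pm|h$ with $|u'|<h$, and $u'$ is matched with $u$, put $\omega$ in $A'_v$ for $v=u^\pm|k$. Here $v\in A$ by (S2) and Step 1.
\item[(R2)] If $\omega=(u')^\pm|h$ with $|u'|<h$, and $u'$ is unmatched, put $\omega$ in $A'_v$, where $v$ is the owner of $u'$.
\item[(R3)] Put any other $\omega$ whose last letter is not plain in $A'_v$, where $v$ is the owner of $\omega$.
\end{enumerate}

Fix $v\in A$ and a weight $l$, and let $\nu$ be the number of addresses of weight $l$ in $v\SE^C$. We claim that these rules put at most $\nu/2$ addresses of weight $l$ in $A'_v$. There are three contributions.

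The addresses placed by (R2) or (R3) through the owner of a new address lie in $\beta(v)\SE^C$ and do not end with a plain letter. By (C5), at most $\nu/4$ of them have weight $l$.

An address placed by (R2) or (R3) through the owner of an old address has the form $\alpha'\gamma$. Here some share of $\alpha'$ is allotted to some $\alpha\in v\SG^T$, and $\gamma$ has no plain letter. The address $\alpha\gamma\in v\SE^C$ has the same weight, and it arises from at most $R^2$ choices of $\alpha'$. None of its last $C$ letters is plain. By (C5), this contribution is at most $R^24^{-C}\nu\le\nu/8$.

Rule (R1) places one address in $A'_v$ for each end in $[v]$ of a matched address $u$. At most one such end has $|u|<k$. For the others, $u$ extends $v$ and $|u|<k+2c$. So (R1) places at most $2s^{2c}$ addresses. Let $\omega=(u')^\pm|h$ be one of them. Since $u$ and $u'$ are linked, the longer of the two has $c$ more letters and weight larger by $c\Lambda$. Hence $|l(\omega)-l(u^\pm|h)|\le c\Lambda$. The last $C-2c\ge c\Lambda$ letters of $u^\pm|h$ are frame rows, whose weights lie in $[1,\Lambda-1]$. Therefore
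$$c\Lambda\le l(u^\pm|h)-l(v)\le C\Lambda-c\Lambda,\qquad\text{and so}\qquad 0\le l(\omega)-l(v)\le C\Lambda.$$
If $l(\omega)=l$, it follows from (C5) that $\nu\ge2^C$. Thus this contribution is at most $\nu/8$ by \eqref{eq:const}, and the claim follows.

The addresses not yet placed are those which end with a plain letter. The sets $A\SE^C$ and $A'\SE^C$ are balanced. By the claim, we can therefore distribute the remaining addresses so that $v\SE^C$ and $A'_v$ are balanced for every $v\in A$. Then, in each weight, at least half of the addresses in $A'_v$ end with a plain letter. Condition (S2) for the new stage follows from Step 1, (R1) and (R2).

\medskip
\emph{Step 4: comparison of contexts.} Fix $v\in A$. Let $W$ be the set of extensions of $v$ of length at least $k+c$. Let $W'$ consist of $A'_v\SE^*$ together with the addresses of length in $[k+c,h)$ owned by $v$. An address in $A'\SE^C$ which ends with a wide letter or a start letter lies in $A'_v$ exactly when $v$ owns it. In particular $W'\SG\subset W'$. We show that
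\begin{equation}\label{eq:WW}
W\approx_RW'.
\end{equation}
For $i>k$, let $W_i\subset W$ and $W'_i\subset W'$ consist of the addresses whose last non-wide letter is in position $i$. Let $W_0$ and $W'_0$ consist of the remaining addresses.

The set $W_0$ is the disjoint union of the sets $\alpha\SG^r\SG^*$, $\alpha\in v\SG^T$. The set $W'_0$ is the disjoint union of the shares allotted to these $\alpha$. A share allotted to $\alpha$ has exactly $1/R$ times as many addresses of each context as $\alpha\SG^r\SG^*$. Since $\alpha$ has between $1$ and $R^2$ shares, $W_0\approx_RW'_0$.

For $k<i<h$, the set $W'_i$ consists of the addresses of length at least $k+c$ in $\beta(v)\SE^{i-k-1}(\SE\setminus\SG)\SG^*$. For $i>h$, we have $W'_i=A'_v\SE^{i-h-1}(\SE\setminus\SG)\SG^*$. In both cases $W_i\approx_{R/2}W'_i$ by Lemma~\ref{lem:compare}(i).

For $i=h$, the same lemma would give the factor $R/2$ if $A'_v$ were replaced by $\beta(v)\SE^C$. These two sets contain the same addresses ending with a start letter. Their addresses of weight $l$ which end with a plain or frame letter all have context $(h,0^l)$, and each set contains between $\nu/2$ and $\nu$ of them. So the replacement costs a factor of at most $2$, and $W_h\approx_RW'_h$. This proves \eqref{eq:WW}.

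The ripe addresses of length $h+T$ in $W$ and $W'$ form the sets $v\SE^C\SG^T$ and $A'_v\SG^T$. So (S1) holds for the new stage. By Step 1 and (R2), the unmatched addresses with ends in $[v]$, respectively in $[A'_v]$, are exactly the unmatched elements of $W$, respectively of $W'$. All matched addresses have length less than $k+2c$. So (S3) follows from Lemma~\ref{lem:compare}(ii), with $k+c$ in place of $k$.

The hypotheses are symmetric in $E$ and $F$, which gives the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:suf}}]
Start from the stage of rank $0$ and apply Lemma~\ref{lem:refine} alternately for $E$ and for $F$. We obtain stages of ranks $iC$, $i\ge0$, each refining the previous one. For $i\ge2$, the addresses in any part of rank $iC$, on either side, have a common prefix of length $(i-2)C$. Hence there is a unique bijection $\Phi$ of $\SE^\N$ such that $\Phi([A])=[A']$ for all parts of all stages.

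We check that $\Phi$ is admissible with $C_0=3C$. Given $y$ and $k$, choose $i$ with $k+2C\le iC<k+3C$, and let $A$ be the part containing $y|iC$. All addresses in $A'$ begin with $\Phi(y)|k$, which gives (A1). One of them has weight $l(y|iC)$, which gives (A2). Every address is eventually matched with a linked address, so (S2) gives (A3). The same arguments apply to $\Phi^{-1}$. Lemma~\ref{lem:lift} completes the proof.
\end{proof}

\section{\textbf{Counter machines and patterns}}\label{sec:machine}

A \emph{two-counter machine} $\M$ is a finite list of instructions of three types.
\begin{itemize}
\item Add $1$ to counter $i$ and go to a given instruction.
\item Test counter $i$. If it is zero, go to one given instruction. Otherwise subtract $1$ and go to another.
\item Halt.
\end{itemize}
The machine starts at the first instruction with both counters zero. The set of machines which do not halt is not recursively enumerable \cite{Min}.

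An instruction of the first type has one \emph{move}, an \emph{increment}. An instruction of the second type has two moves, a \emph{zero move} and a \emph{decrement}. The computation of $\M$ is a finite or infinite sequence of moves $\tau_1\tau_2\cdots$. Let $\Sigma$ consist of all moves and two further letters $e_1,e_{-1}$.

A word over $\Sigma$ is \emph{legal} if it is a prefix of $\tau_1\tau_1\tau_2\tau_2\cdots$. A word $x_1\dots x_t$ of moves is \emph{well formed} if $x_1$ belongs to the first instruction, $x_{2i}=x_{2i-1}$, and $x_{2i+1}$ belongs to the instruction to which $x_{2i}$ leads, whenever these letters exist.

\subsection{A labelled graph}
We build a finite directed graph from the following disjoint pieces. Its edges are labelled by words over $\Sigma$ of length between $1$ and $6$, and some of its vertices are \emph{initial}. Powers denote repetition of a letter.
\begin{enumerate}
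\item A non-initial vertex $0$, with a loop $x^3$ for every $x\in\Sigma$.
\item Two initial vertices $q=\pm1$. Each has a loop $\tau^3$ for every move $\tau$, and an edge $e_q^3$ to $0$.
\item A deterministic finite automaton over the moves, with partially defined transitions, which can read exactly the well formed words. Its start state is initial. A transition on $\tau$ is labelled $\tau^3$. Wherever the transition on a move $\tau$ is undefined, we add an edge $\tau^3$ to $0$.
\item For $i=1,2$, an initial vertex $d_i$. It has a loop $\tau^2$ for each increment $\tau$ of counter $i$, a loop $\tau^6$ for each decrement $\tau$ of counter $i$, and a loop $\tau^3$ for each other move. It has an edge $\tau^3$ to $0$ for each decrement $\tau$ of counter $i$.
\item For $i=1,2$, an initial vertex $z_i$ and a non-initial vertex $z_i'$. The vertex $z_i$ has loops $\tau^3$ and $\tau^6$ for each increment $\tau$ of counter $i$, a loop $\tau^2$ for each decrement $\tau$ of counter $i$, and a loop $\tau^3$ for each other move. For each zero move $\tau$ of counter $i$, there is an edge $\tau^2$ from $z_i$ to $z_i'$ and an edge $\tau$ from $z_i'$ to $0$.
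\end{enumerate}

\begin{lemma}\label{lem:graph}
Let $x_1\dots x_t$ be legal, let $x\in\Sigma$, and put $\omega=x_1^3\cdots x_t^3x^3$.

(i) If $x_1\dots x_tx$ is not legal, then there is a path with label $\omega$ and exactly $t+1$ edges from an initial vertex to $0$.

(ii) If $x=e_q$, then every path with label $\omega$ which starts at an initial vertex other than $q$ has at least $t+2$ edges.
\end{lemma}

\begin{proof}
Give an edge whose label has length $k$ the \emph{cost} $1-k/3$. The cost of a path with label $\omega$ is its number of edges minus $t+1$. Each complete step of the computation contributes six letters to $\omega$.

(i) If $x=e_q$, use the vertex $q$. If $x$ is a move and $x_1\dots x_tx$ is not well formed, use the automaton (3). In the remaining case $t$ is even, and after $t/2$ steps the machine is at a test of some counter $i$, of which $x$ is the wrong move.

If $x$ is the decrement, then counter $i$ is zero. Read $x_1^3\cdots x_t^3$ at $d_i$. Each increment of counter $i$ costs $1$ and each decrement costs $-1$, so the total cost is $0$. Then go to $0$ at no cost.

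If $x$ is the zero move, then counter $i$ has had some number $J$ of decrements and at least $J+1$ increments. Read $x_1^3\cdots x_t^3$ at $z_i$, using a loop $\tau^6$ for exactly $J+1$ of these increments. The cost is $J-(J+1)=-1$. Then go to $0$ through $z_i'$ at cost $1$.

(ii) Such a path can read $e_q$ only at the vertex $0$, so it enters $0$ while reading $x_1^3\cdots x_t^3$. It cannot enter from the pieces (2) or (3), because $x_1\dots x_t$ is a well formed word of moves. So it starts at some $d_i$ or $z_i$. Let $I$ and $J$ be the numbers of letters read by the loops at that vertex which are increments and decrements of counter $i$, respectively.

A path leaves $d_i$ before a true decrement of counter $i$ has been completely read. So $J<I$, and the cost is $(I-J)/6>0$. A path leaves $z_i$ at a true zero move of counter $i$. So $I=J$, and the cost is at least $(J-I)/6+1=1$. In both cases the path has more than $t+1$ edges.
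\end{proof}

\subsection{The patterns}
Number the vertices other than $0,\pm1$ by $3,5,7,\dots$, and let $D$ be the largest vertex plus one. For a vertex $q\ne0$, put $\bar q=q+q/|q|$. This is a non-zero even number, so it is not a vertex. Let $B=\#\Sigma+3$ and identify $\Sigma$ with $\{2,\dots,B-2\}$. For $\omega=\omega_1\dots\omega_k\in\Sigma^*$ and integers $|q|,|q'|\le D$, define
\begin{gather*}
\sigma_q=1\,0^{D+q},\qquad \code(\omega)=1\,0^{2D}\omega_1\,0^{2D}\omega_2\cdots0^{2D}\omega_k,\\
\langle q,\omega,q'\rangle=0^{D-q}\,\omega_1\,0^{2D}\omega_2\cdots0^{2D}\omega_k\,0^{D+q'}\qquad(k\ge1).
\end{gather*}
Let $\SP$ be the set of the following words:
\begin{itemize}
\item the \emph{edge word} $\langle q,\omega,q'\rangle$, for each edge from $q$ to $q'$ with label $\omega$;
\item the word $\langle\bar q,\omega,q'\rangle$, for each such edge with $q\ne0$;
\item the words $0^{\Lambda-1}$ and $0^\Lambda$, where $\Lambda-1$ is the largest length of the preceding words.
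\end{itemize}
Note that $\Lambda-1>2D$. We call the words $\langle0,x^3,0\rangle$ \emph{standard}. By construction, every non-standard word of $\SP$ remains in $\SP$ either when one initial zero is added or when one is removed.

If $\bp_1,\dots,\bp_k$ are the edge words of a path from $q$ to $q'$ with label $\omega$, then
\begin{equation}\label{eq:path}
\sigma_q\bp_1\cdots\bp_k=\code(\omega)\,0^{D+q'}.
\end{equation}
This includes the empty path. The converse also holds.

\begin{lemma}\label{lem:parse}
Let $q$ be a vertex and let $\bp_1,\dots,\bp_k\in\SP$, where $\bp_k$ has a non-zero symbol. If $\sigma_q\bp_1\cdots\bp_k$ is $\code(\omega)$ followed by zeros, then $\bp_1,\dots,\bp_k$ are the edge words of a path from $q$ with label $\omega$.
\end{lemma}

\begin{proof}
Consecutive non-zero symbols of $\code(\omega)$ are separated by exactly $2D$ zeros. So no $\bp_i$ is $0^{\Lambda-1}$ or $0^\Lambda$. For the same reason, a word ending with exactly $D+q'$ zeros must be followed by a word $\langle q',\cdot\,,\cdot\rangle$. Since $q'$ is a vertex, this is an edge word.
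\end{proof}

\begin{lemma}\label{lem:halt}
If $\M$ halts, then there is $T\ge1$ such that $\sigma_0\SP^T\subset\bigcup_{q\text{ initial}}\sigma_q\SP^T$.
\end{lemma}

\begin{proof}
Let $T$ exceed the length of every legal word, and let $\bp_1,\dots,\bp_T\in\SP$. Take $t\ge0$ maximal such that $\bp_i=\langle0,x_i^3,0\rangle$ for $i\le t$, with $x_1\dots x_t$ legal. Then $t<T$. It suffices to show that $\sigma_0\bp_1\cdots\bp_{t+1}\in\sigma_q\SP^{t+1}$ for some initial $q$.

If $\bp_{t+1}$ is standard, this follows from Lemma~\ref{lem:graph}(i) and \eqref{eq:path}. Suppose that it is not. By \eqref{eq:path}, the loops at $-1$ show that $\sigma_0\bp_1\cdots\bp_t$ with one final zero removed lies in $\sigma_{-1}\SP^t$. The loops at $1$ show that $\sigma_0\bp_1\cdots\bp_t0\in\sigma_1\SP^t$. Use the first factorization if $0\bp_{t+1}\in\SP$, and the second if $\bp_{t+1}\in0\SP$.
\end{proof}

\section{\textbf{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}}}\label{sec:proof}

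\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\emph{The carpets.} Let $B$, $D$, $\Lambda$ and $\SP$ be as in Section~\ref{sec:machine}. Take the four frame rows, two wide rows for each pattern in $\SP$, and a start row with pattern $\sigma_q$ for each initial vertex $q$. Take one more start row $j_0$, whose pattern is $\sigma_0=10^D$ in $E$ and $0^{D+1}$ in $F$. Add enough plain rows for (C5) to hold.

Let $m=2\#\SE+10B^\Lambda$ and $n=m^2$, and place the rows as required by (C2). In each row of $E$, put consecutive digits one column apart where (C1) demands it, and three columns apart otherwise. Begin at column $1$ in start rows and plain rows, and push the frame rows to the appropriate side. Begin at column $0$ in a wide row, and move its last digit to column $n-1$. This respects (C1), because no pattern contains the symbol $B-1$, so the last two digits of a row are never required to be neighbours.

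In row $j_0$ of $E$, the only neighbouring digits are those with indices $0(B-1)^D$ and $10^D$. Moving the second of them one column to the right gives a row with pattern $0^{D+1}$, and this defines $F$. So $E$ and $F$ are companions, they are computed from $\M$, and (i) and (ii) hold.

\medskip
\emph{Suppose that $\M$ halts.} Let $T$ be given by Lemma~\ref{lem:halt}. In $E$, every word which $j_0$ contributes to \eqref{eq:hyp} is also contributed by another start row. In $F$, the row $j_0$ has the same pattern as a plain row. So the set \eqref{eq:hyp} is the same for both carpets, and $E\sim F$ by Theorem~\ref{thm:suf}.

\medskip
\emph{Suppose that $\M$ does not halt and that $E\sim F$.} Let $C$ be given by Theorem~\ref{thm:nec}. Put
$$t=2C+1,\qquad r_0=\Lambda(C+1)+1.$$
Let $x_1\dots x_t$ be the legal word of length $t$, and put $\omega_\epsilon=x_1^3\cdots x_t^3e_\epsilon^3$ for $\epsilon=\pm1$. Choose a wide row $g(x)$ with pattern $\langle0,x^3,0\rangle$ for each $x\in\Sigma$, and a wide row $\zeta$ with pattern $0^\Lambda$. The two addresses
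$$\by_\epsilon=j_0\,g(x_1)\cdots g(x_t)\,g(e_\epsilon)\,\zeta^t$$
have the same length $H=2t+2$ and the same weight $W$.

Define the \emph{deficit} of an address by $\delta(u)=\Lambda|u|-l(u)$. It is non-negative and additive under concatenation. Both addresses $\by_\epsilon$ have the deficit
$$\delta_0=\Lambda H-W=\Lambda(t+2)-|\code(\omega_\epsilon)|-D.$$
We apply Theorem~\ref{thm:nec} to the set $\SU$ of all addresses
$$u(\epsilon_1,\dots,\epsilon_r)=\by_{\epsilon_1}\cdots\by_{\epsilon_r}\,g(e_1),\qquad 1\le r\le r_0,\quad\epsilon_i=\pm1.$$

Let $u=u(\epsilon_1,\dots,\epsilon_r)$. Its record in $E$ is
$$0^{(r-1)W}\,\code(\omega_{\epsilon_r})\,0^{D+\Lambda t}\,\langle0,e_1^3,0\rangle.$$
By Theorem~\ref{thm:nec}(a), the record of $\hat u$ in $F$ is the same up to final zeros. In $F$, the symbol $1$ occurs only at the beginning of the patterns $\sigma_q$ with $q$ initial. So the last non-wide letter of $\hat u$ has such a pattern $\sigma_q$, and the letters before it have total weight $(r-1)W$. Define the \emph{core} of $\hat u$ to be the subword which runs from this letter to the letter supplying the last symbol of $\code(\omega_{\epsilon_r})$.

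That symbol is followed in the record by $2D+\Lambda t$ zeros and then by a non-zero symbol. The pattern of the last letter of the core is too short to cross this gap, and it ends with at most $2D$ zeros. Hence at least $t+1$ letters of $\hat u$ follow the core. By Lemma~\ref{lem:parse}, the wide letters of the core describe a path from $q$ with label $\omega_{\epsilon_r}$. Edge labels have length at most $6$, so this path has at least $3(t+1)/6=C+1$ edges. Since $|\hat u|\le rH+1+C$, we conclude that
\begin{gather}
\text{the core ends at a position $\le rH+C-t\le rH$},\label{eq:end}\\
\text{the core begins at a position $\le rH-t-1=(r-1)H+t+1$}.\label{eq:begin}
\end{gather}

Fix $\epsilon_1,\dots,\epsilon_{r-1}$. The two addresses $u(\epsilon_1,\dots,\epsilon_{r-1},\pm1)$ have the same first $(r-1)H+t+1$ letters. By \eqref{eq:begin} and Theorem~\ref{thm:nec}(c), their images agree up to and including the first letter of either core. That letter is the unique letter of positive weight which is preceded by total weight $(r-1)W$. So the vertex $q$ does not depend on $\epsilon_r$.

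We may therefore choose $\epsilon_1,\dots,\epsilon_{r_0}$ one after another so that, at each step, $\epsilon_r$ differs from the corresponding vertex $q$. By Lemma~\ref{lem:graph}(ii), the $r$-th core then has at least $t+3$ letters. Its weight is at most $|\code(\omega_{\epsilon_r})|+2D$. So its deficit is at least $\delta_0+\Lambda-D\ge\delta_0+1$.

Now let $u=u(\epsilon_1,\dots,\epsilon_{r_0})$. By \eqref{eq:end} and Theorem~\ref{thm:nec}(c), each of these $r_0$ cores, together with the letters before it, is a prefix of $\hat u$. The cores begin at different positions, and each consists of a start letter followed by wide letters. So they are disjoint, and
$$\delta(\hat u)\ge r_0(\delta_0+1).$$
On the other hand $|\hat u|\le r_0H+1+C$. Also $l(\hat u)\ge r_0W$, because the record has a non-zero symbol beyond position $r_0W$. Hence
$$\delta(\hat u)\le r_0\delta_0+\Lambda(C+1).$$
This contradicts the choice of $r_0$, and (iii) follows.
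\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:main}}]
By Theorem~\ref{thm:main}, no procedure, given a pair of carpets in $\mathcal M_t$, stops exactly when they are not equivalent. If (i) were false, a search for $k$ with $I_k(E)\ne I_k(F)$ would be such a procedure.

For (ii), suppose that a computable integer bound $L$ exists. Let $E_k$ and $F_k$ be the sets of lower left corners of the basic rectangles of rank $k$. They are within Hausdorff distance $\varepsilon_k=2^{1-k}$ of $E$ and $F$. A bijection $f:E\to F$ with constant $L$ exists if and only if, for every $k$, there is a set $\Gamma_k\subset E_k\times F_k$ which projects onto both factors and satisfies
$$|b-b'|\le L|a-a'|+4L\varepsilon_k,\qquad|a-a'|\le L|b-b'|+4L\varepsilon_k$$
for all $(a,b),(a',b')\in\Gamma_k$. Indeed, given $f$, take all pairs $(a,b)$ with $|a-z|\le\varepsilon_k$ and $|b-f(z)|\le\varepsilon_k$ for some $z\in E$. Conversely, a Hausdorff limit of a subsequence of the $\Gamma_k$ is the graph of such a bijection. For each $k$, the existence of $\Gamma_k$ is a finite check. So a search for a value of $k$ at which it fails would again be a procedure of the excluded kind.

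For (iii), apply Theorem~\ref{thm:main} to a machine which halts exactly when it finds a contradiction in ZFC. The proof of the theorem can be carried out in ZFC, so ZFC proves that $E\not\sim F$ is equivalent to the consistency of ZFC. The assertion follows from G\"odel's second incompleteness theorem.
\end{proof}

\end{document}
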